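\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}\newtheorem{defi}{Definition}
\theoremstyle{remark}\newtheorem{ex}[defi]{Example}
\theoremstyle{plain}\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}\newtheorem{fact}[defi]{Fact}
\newtheorem{introthm}{Theorem}\renewcommand{\theintrothm}{\Alph{introthm}}
\newcommand{\C}{\mathbb C}\newcommand{\B}{\mathcal B}\newcommand{\A}{\mathcal A}
\newcommand{\uu}{\mathfrak u}\newcommand{\pp}{\mathfrak p}

\title[Springer fibers of types B, C and D]{Springer fibers of types B, C and D with any number of blocks: representations and cohomology rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give an explicit model for the Springer representation on the total homology of every Springer fiber of type $B$, $C$ or $D$, including the actions of the component group and of the Chern classes. We then determine the cup product in this model. The cohomology ring is the sum of the image of the cohomology of the flag variety and an ideal whose cube is zero. In type $D$ its square is already zero. This extends results of Stroppel and Wilbert from two Jordan blocks to all Jordan types. As an application we decide when restriction from the flag variety is surjective in cohomology.
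\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and summary}
Let $E$ be a complex vector space of dimension $2n$ or $2n+1$ with a nondegenerate symmetric or symplectic form. Let $\B$ be the variety of isotropic flags $F_1\subset\dots\subset F_n$. For a nilpotent $x$ in $\mathfrak{so}(E)$ or $\mathfrak{sp}(E)$, the Springer fiber $\B_x\subseteq\B$ consists of the $x$-stable flags. Its homology carries the Springer action of $W=S_n\ltimes\{\pm1\}^n$ and the action of the classes $X_i=c_1((F_i/F_{i-1})^*)$. It is therefore a module over $\A=\C[X_1,\dots,X_n]\rtimes W$. The component group $A$ of the centralizer of $x$ in $\mathrm{SO}(E)$ or $\mathrm{Sp}(E)$ acts by automorphisms of this module.

In type $A$ the cohomology ring of a Springer fiber was found by De Concini and Procesi \cite{DP} and Tanisaki \cite{Ta}. In the other classical types it is usually not generated by the $X_i$. Stroppel and Wilbert \cite{SW}, building on \cite{RT,ES}, described the two group actions and the ring when $x$ has two Jordan blocks. Kumar and Procesi \cite{KP} and Hoang \cite{Ho1} treated families for which $H^*(\B)\to H^*(\B_x)$ is surjective. For general $x$ the graded character is computed by the Lusztig--Shoji algorithm, and Kato \cite{Ka} characterized the $\A$-module by a universal property. We know of no earlier description of the ring in general.

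This article describes both the module and the ring for all $x$. The homology of a product of spheres, used in \cite{SW}, is replaced by a space of polynomial maps into $(\C^r)^{\otimes n}$, where $r$ is essentially the number of Jordan blocks.

\subsection{Colourings}\label{sec:col}
Let $\lambda=(\lambda_1\ge\dots\ge\lambda_r)$ be the Jordan type of $x$. \emph{In type $C$ we append one part $0$.} An integer is \emph{good} if it is odd in types $B$ and $D$, or even in type $C$. Otherwise it is \emph{bad}. The rows of $\lambda$ of a given length form a \emph{block}. A bad block has an even number of rows, and we divide it into \emph{pairs} of consecutive rows. A block is \emph{odd} or \emph{even} according to its number of rows.

\begin{defi}
For $c\in\{\pm1\}^r$ put $g_j=c_1+\dots+c_j$ and $g_0=0$. These numbers are the \emph{heights} of $c$. We call $c$ a \emph{colouring} if
\begin{itemize}
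\item $c_{j+1}=-c_j$ whenever rows $j,j+1$ form a pair or lie in one good block,
\item $g_r\in\{0,1\}$, and in type $C$ also $c_r=(-1)^{r-1}$.
\end{itemize}
Two colourings belong to the same \emph{class} if they agree on the good rows.
\end{defi}

The \emph{alternating} colourings are $c^0=(+,-,+,\dots)$ and, in type $D$, also $-c^0$. We write $\eta_0$ for the class of $c^0$.

Let $a_m$ act by $-1$ on one Jordan block of good size $m>0$ that is an orthogonal summand, and by $1$ on its complement. The group $A$ is generated by the $a_m$ in type $C$, and by their products of two in types $B$ and $D$. A class $\eta$ defines a character of $A$ by $\chi_\eta(a_{\lambda_j})=(-1)^{j-1}c_j$. Different classes give different characters, except that $\chi_\eta=\chi_{-\eta}$ in type $D$.

Put $\kappa=1,\frac12,0$ in types $B,C,D$ respectively, and define
\begin{equation}\label{eq:mu}
\begin{aligned}
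\mu_j&=\tfrac12(\lambda_j+1)+c_j(g_{j-1}-\kappa)&&\text{for a good row }j,\\
\mu_i&=\tfrac12\lambda_i+c_i(g_{j-1}-\kappa)&&\text{for $i$ in the pair }\{j,j+1\}.
\end{aligned}
\end{equation}
The $\mu_j$ of colour $+$ and those of colour $-$ form a bipartition $\mu(\eta)$ of $n$, which depends only on the class of $c$.

\subsection{The Weyl group and component group actions}
Let $V=V^+\oplus V^-$, where $V^+$ and $V^-$ have ordered bases of sizes $\lceil r/2\rceil$ and $\lfloor r/2\rfloor$. Let $K=\mathrm{GL}(V^+)\times\mathrm{GL}(V^-)$, with upper triangular Borel subgroup $B_K$. Let $\pp$ be the space of endomorphisms of $V$ which interchange $V^+$ and $V^-$.

A colouring $c$ lists the basis as $e_1,\dots,e_r$, with $e_j$ the next unused vector of colour $c_j$. Let $\uu_c\subseteq\pp$ consist of the operators that are strictly upper triangular in this order, and put $\uu_\eta=\bigcup_{c\in\eta}\uu_c$. Regarding $\mu=\mu(\eta)$ as a character of $B_K$, we define
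\[
M_\eta=\{\text{polynomial maps } f\colon\uu_\eta\to V^{\otimes n}\mid f(bub^{-1})=\mu(b)^{-1}\,b\,f(u)\text{ for }b\in B_K\}.
\]
The algebra $\A$ acts as follows. The group $S_n$ permutes the tensor factors. The $i$th sign change acts on the $i$th factor by $\pm1$ on $V^\pm$. Finally $(X_if)(u)=u^{(i)}f(u)$, where $u^{(i)}$ is $u$ acting on the $i$th factor.

\begin{introthm}\label{thmA}
Let $d=\dim\B_x$. There is an isomorphism of $\A$-modules
\[
H_*(\B_x)\cong\bigoplus_\eta M_\eta,
\]
under which maps of degree $i$ correspond to $H_{2(d-i)}(\B_x)$ and $A$ acts on $M_\eta$ by $\chi_\eta$.
\end{introthm}

\begin{ex}
Let $\lambda=(2n-k,k)$ in type $D$ with $k$ odd. Then $\uu_{\eta_0}$ is the line spanned by the operator $e_2\mapsto e_1$. Evaluation at this operator identifies $M_{\eta_0}$ with the span of the basis tensors having at most $\frac{k-1}2$ factors $e_2$. With $V=H_*(\mathbb S^2)$, this is the subspace of $H_*((\mathbb S^2)^n)$ found in \cite{SW}.
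\end{ex}

\subsection{The cohomology ring}
For $c\in\eta$, let $Y_c\subseteq M_\eta^*$ be spanned by the functionals
\[
[u;v]\colon f\mapsto\langle v,f(u)\rangle,\qquad u\in\uu_c,\quad v\in(V^*)^{\otimes n}.
\]
By Theorem~\ref{thmA}, the $Y_c$ are graded $\A$-submodules whose sum is $H^*(\B_x)$. So it is enough to multiply elements of the $Y_c$.

Put $m_0=1$ in types $B$ and $D$, and $m_0=0$ in type $C$. A colouring $c$ is \emph{exceptional} if $r$ is odd, the block of length $m_0$ is odd, $c_1=-1$, and $c$ alternates on the rows longer than $m_0+1$.

\begin{introthm}\label{thmB}
The isomorphism of Theorem~\ref{thmA} can be chosen so that the following hold.
\begin{enumerate}
\item $Y_{c^0}$ is the subring generated by the $X_i$. In type $D$ we have $Y_{-c^0}=\varepsilon Y_{c^0}$, where $\varepsilon$ is $1$ on one component of $\B$ and $-1$ on the other. The class $\varepsilon$ acts by interchanging $V^+$ and $V^-$.
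\item If $c$ and $c'$ are not alternating, then $Y_cY_{c'}=0$, unless one of them is exceptional and the other has no negative height.
\item The remaining products are given by Proposition~\ref{prop:exc}.
\end{enumerate}
\end{introthm}

Let $\mathfrak n$ be the sum of the $Y_c$ with $c$ not alternating. It is an ideal, and $H^*(\B_x)$ is the sum of $\mathfrak n$ and the image of $H^*(\B)$. Among any three non-alternating colourings, two have zero product by (2), so $\mathfrak n^3=0$. Moreover $\mathfrak n^2=0$ in type $D$, in type $B$ when the part $1$ has even multiplicity, and in type $C$ when $x$ has an odd number of Jordan blocks. Example~\ref{ex:nonzero} shows that $\mathfrak n^2$ can be nonzero.

\subsection{An application}
\begin{introthm}\label{thmC}
The image of $H^*(\B)\to H^*(\B_x)$ equals $H^*(\B_x)^A$ if and only if one of the following holds.
\begin{enumerate}
\item[(i)] For every bad part $b$ of $\lambda$, at least one of $b\pm1$ is a part. In type $C$ the appended $0$ counts as a part.
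\item[(ii)] The type is $D$, all parts are even, and any two differ by at most $2$.
\end{enumerate}
The map is surjective if and only if, in addition, the positive good blocks are as follows: exactly one in type $B$; none, or a single odd one, in type $C$; at most one, or exactly two odd ones, in type $D$.
\end{introthm}

Hoang, Krylov and Matvieievskyi conjectured a list of the surjective cases \cite[Conjecture B.7]{HKM}; we use its statement in \cite[\S1.2]{Ho1}. Theorem~\ref{thmC} confirms the list in types $B$ and $C$. In type $D$ it gives surjectivity for every partition on the list, and also for others, such as $(4,4,3,1)$.

\subsection{Related constructions and scope}
The space $M_\eta$ is modelled on the associated graded of a tempered representation of $\mathrm U(p,q)$, followed by the functor studied in \cite{EFM,CT}. Proposition~\ref{prop:gen} is an elementary counterpart of generation theorems of Davis and Vilonen \cite{DV}. Its proof is a lowest $K$-type estimate in the style of Vogan. Similar line bundles appear in \cite{FI,OS}. When all parts are good, raising operator formulas for the graded character are due to Shoji, Waldspurger and La; see \cite{La}. Smooth components of $\B_x$ were constructed in \cite{FM}, and the matchings implicit in Section~\ref{sec:towers} are related to the noncrossing partitions of \cite{Ho2}.

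Our proofs use the Springer correspondence and Kato's theorem. We do not obtain a topological model of $\B_x$, a minimal list of relations, or results over $\mathbb Z$.

\subsection*{Notation and conventions}
Coefficients are complex. We use Lusztig's normalization of the Springer action. Thus $W$ acts on $H^*(\B_x)$ by ring automorphisms, and the invariants are the constants. Odd homology vanishes \cite{DLP}. In type $D$ the variety $\B$ has two components, and the $W$-action is induced from the Springer action on one of them. The usual Springer fiber is one half of $\B_x$, with cohomology ring $H^*(\B_x)/(\varepsilon-1)$.

\section{Equivariant maps and the proof of Theorem~\ref{thmA}}

\subsection{Recollections}
For a dominant weight $\nu=(\alpha;\beta)$ of $K$, let $V_\nu$ be the irreducible $K$-module. If $\nu$ is a bipartition of $n$, the highest weight vectors of weight $\nu$ in $V^{\otimes n}$ form the irreducible $W$-module $L_\nu$. In particular $L_{\mu(\eta)}$ is the space of constant maps in $M_\eta$.

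The \emph{symbol} of $\nu$ is
\[
s(\nu)=\bigl(\alpha_i-2(i-1)+\kappa\,;\ \beta_i-2(i-1)-\kappa\bigr).
\]
By \eqref{eq:mu}, the entry of $s(\mu(\eta))$ in row $j$ does not depend on the colouring. It is
\begin{equation}\label{eq:s}
s_j=\tfrac12(\lambda_j+3)-j\ \text{ for a good row},\qquad s_j=s_{j+1}=\tfrac12\lambda_j+1-j\ \text{ for a pair}.
\end{equation}
This sequence $s(\lambda)$ is weakly decreasing, with ties only inside pairs. All definitions so far make sense for partitions padded with further zeros.

\begin{fact}[Springer correspondence, \cite{Sh}, {\cite[\S\S11--13]{Lu}}]\label{fact:spr}
The module $L_\nu$ belongs to Jordan type $\lambda$ exactly when the entries of $s(\nu)$ form the multiset $s(\lambda)$. These $\nu$ are the $\mu(\eta)$. We have $H_{2d}(\B_x)=\bigoplus_\eta L_{\mu(\eta)}$, and $A$ acts on $L_{\mu(\eta)}$ by $\chi_\eta$.
\end{fact}

For $z\in\mathbb R^r$ let $\Phi(z)$ be the minimum of $\sum_j(j-1)z_j$ over all rearrangements of $z$. It is attained when $z$ is decreasing. If $\lambda$ has $b$ pairs, the formula for the dimension of a centralizer gives $d=\frac12\sum_j(j-1)\lambda_j+\frac b2+\mathrm{const}$. Hence
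\begin{equation}\label{eq:dim}
\dim\B_x=\Phi(s(\lambda))+\mathrm{const},
\end{equation}
where the constants depend only on $r$ and the type.

\begin{fact}[{Kato \cite[Theorem 3.5]{Ka}}]\label{fact:kato}
We have $H_*(\B_x)=\bigoplus_\eta H_\eta$, where $H_\eta$ is the $\A$-submodule generated by $L_{\mu(\eta)}$. Suppose a graded $\A$-module is generated by a copy of $L_{\mu(\eta)}$ in a single degree, and all its other $W$-constituents belong to orbits of larger dimension than that of $x$. Then it is a quotient of $H_\eta$.
\end{fact}

In type $D$ both facts are usually stated for $\mathrm{SO}(E)$. The versions above follow by induction from the Weyl group of type $D$ to $W$.

\subsection{Vanishing and generation}
Fix $\eta$, write $\mu=\mu(\eta)$, and put
\[
\Gamma^i=R^i\mathrm{Ind}_{B_K}^K\bigl(\C[\uu_\eta]\otimes\C_{-\mu}\bigr).
\]
These are graded $K$-equivariant $\C[\pp]$-modules, and $M_\eta=(\Gamma^0\otimes V^{\otimes n})^K$.

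\begin{prop}\label{prop:gen}
We have $\Gamma^i=0$ for $i>0$. The module $\Gamma^0$ is generated by its degree zero part $V_\mu^*$. Every constituent $V_{\nu'}^*$ of positive degree satisfies $\Phi(s(\nu'))<\Phi(s(\mu))$.
\end{prop}

\begin{proof}
Put $\rho=(0,-1,\dots;0,-1,\dots)$. By Bott's theorem, $R\mathrm{Ind}(\C_{-\nu})$ is either zero or a shift of $V_{\nu'}^*$, where $\nu'+\rho=w(\nu+\rho)$ is dominant. Given $c\in\eta$, write $\phi_c(z)=\sum_j(j-1)z_j$ in the order defined by $c$. Then $\phi_c(s(\mu))=\Phi(s(\mu))$.

\emph{Constituents of $\Gamma^i$.} A nonzero monomial on $\uu_\eta$ is nonzero on some $\uu_c$. If its degree is positive, it contributes a weight $-\nu$ where $\nu-\mu$ is a nonempty sum of roots $\epsilon_j-\epsilon_k$ with $j<k$. Also $\nu'-\nu$ is a sum of positive roots of $K$. Therefore
\begin{equation}\label{eq:lower}
\Phi(s(\nu'))\le\phi_c(s(\nu'))\le\phi_c(s(\nu))<\Phi(s(\mu)).
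\end{equation}

\emph{Constituents of the derived fiber at $0$.} Fix $c\in\eta$. Let $\Delta$ be the set of roots $\epsilon_j-\epsilon_k$ with $j<k$ and $\{j,k\}$ not a pair. Inside its linear span, $\uu_\eta$ is the complete intersection defined by the quadrics $u_{j,j+1}u_{j+1,j}$, one for each pair. These have weight zero. By the Koszul resolution, the weights of $\mathrm{Tor}^{\C[\pp]}(\C[\uu_\eta],\C)\otimes\C_{-\mu}$ are of the form $-\nu$, where $\mu-\nu$ is a sum of distinct roots in $\Delta$ joining rows of opposite colours.

Now $s(\nu')=w\bigl(s(\nu)-(\rho-w^{-1}\rho)\bigr)$, and $\rho-w^{-1}\rho$ is a sum of distinct positive roots of $K$. By \eqref{eq:s}, $s(\mu)=\frac12\lambda+\frac12\sum_{\beta\in\Delta}\beta+t$, where $t$ is a multiple of $(1,\dots,1)$. So $s(\nu')$ is a rearrangement of
\[
\tfrac12\lambda+\tfrac12\textstyle\sum_{\beta\in\Delta}\pm\beta+t.
\]
Let $\pi$ be a permutation of $\{1,\dots,r\}$ and put $\phi_\pi(z)=\sum_j(\pi(j)-1)z_j$. Then $\phi_\pi(\lambda)\ge\phi_c(\lambda)$ and
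\[
\phi_\pi\Bigl(\sum_\Delta\pm\beta\Bigr)\ge-\sum_\Delta|\pi(j)-\pi(k)|\ge-\sum_\Delta(k-j)=\phi_c\Bigl(\sum_\Delta\beta\Bigr).
\]
The second inequality holds because the sum over all $j<k$ does not depend on $\pi$, and each omitted pair contributes at least $1$. Hence
\begin{equation}\label{eq:upper}
\Phi(s(\nu'))\ge\Phi(s(\mu)).
\end{equation}
By the tensor identity, $R\mathrm{Ind}$ commutes with $-\otimes^L_{\C[\pp]}\C$. So \eqref{eq:upper} holds for all constituents of the derived fiber of $R\mathrm{Ind}(\C[\uu_\eta]\otimes\C_{-\mu})$.

Let $i$ be maximal with $\Gamma^i\ne0$. Then $\Gamma^i\otimes_{\C[\pp]}\C$ is nonzero, and it is a cohomology group of the derived fiber. By \eqref{eq:lower} and \eqref{eq:upper} it lives in degree zero. Since $\mu$ is dominant, this forces $i=0$, and $\Gamma^0$ is generated by $V_\mu^*$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}
By Proposition~\ref{prop:gen}, every element of $M_\eta$ has the form $u\mapsto T(u)\omega$. Here $\omega\in L_\mu$, and $T\colon\pp\to\mathrm{End}(V^{\otimes n})$ is polynomial and $K$-equivariant. By polarization and Schur--Weyl duality, such $T$ are spanned by elements of $\A$ multiplied by traces of powers of $u$ on $V^\pm$. Traces of positive powers vanish on $\uu_\eta$. Thus $M_\eta=\A L_\mu$.

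The multiplicity of $L_\nu$ in $M_\eta$ is that of $V_\nu^*$ in $\Gamma^0$. By \eqref{eq:dim} and Proposition~\ref{prop:gen}, the constituents of positive degree belong to orbits of larger dimension. Fact~\ref{fact:kato} gives surjections $H_\eta\to M_\eta$. They are isomorphisms because the total dimensions agree, by Proposition~\ref{prop:dim} in the appendix.\qed

\section{Towers in the Springer fiber}\label{sec:towers}
We construct subvarieties of $\B_x$ on which products can be tested. In this section partitions are padded with zeros, so that $r$ and $V$ stay fixed.

\subsection{Steps}
Let $\ell\ge1$ have even multiplicity $2e\ge0$ in $\lambda$. Let $a$ be the number of longer rows, and assume $k=a+e>0$. If $\ell$ is bad and $e>0$, assume also that $\ell+1$ or $\ell-1$ is a part. The \emph{step at $\ell$} produces the partition $\lambda'$ in which the first $a$ rows are shortened by $2$ and the next $2e$ rows by $1$.

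Put $N_\ell=\ker x\cap\operatorname{im}x^{\ell-1}$. The space $N_\ell/N_{\ell+1}$ carries the nondegenerate form $(x^{\ell-1}v,x^{\ell-1}v')\mapsto\langle x^{\ell-1}v,v'\rangle$. It is symmetric if $\ell$ is good and symplectic if $\ell$ is bad. Let $\mathcal G$ be the variety of subspaces $N_{\ell+1}\subseteq F\subseteq N_\ell$ with Lagrangian image. It has two components if $\ell$ is good and $e>0$, and one otherwise. Every $F\in\mathcal G$ is isotropic, and $x$ induces an operator $x'$ of type $\lambda'$ on $F^\perp/F$. Put
\[
Z=\{F_\bullet\in\B_x\mid F_k\in\mathcal G\}.
\]

A class $\eta$ is \emph{incompatible} with the step if $\ell$ is bad, both $\ell\pm1$ are parts, and the last row of length $\ell+1$ has the same colour as the first row of length $\ell-1$. Otherwise it is \emph{compatible}, and we define a colour $\gamma$ as follows.
\begin{itemize}
\item If $e=0$, put $\gamma=+1$.
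\item If $e>0$ and $\ell$ is good, $\gamma$ is the colour of the first row of length $\ell$.
\item If $e>0$ and $\ell$ is bad, $\gamma$ is the colour of the last row of length $\ell+1$, or the opposite of the colour of the first row of length $\ell-1$.
\end{itemize}
Let $S$ consist of the first $a$ rows and the rows of colour $\gamma$ among the next $2e$. Let $\omega_S\in V^{\otimes k}$ be the antisymmetrized product of the $e_j$ with $j\in S$. It is a highest weight vector.

By \eqref{eq:s}, subtracting the indicator vector $1_S$ turns $s(\lambda)$ into $s(\lambda')$. The colours then define a class $\eta'$ for $\lambda'$ with $\mu(\eta')=\mu(\eta)-1_S$. By \eqref{eq:dim}, $d-\dim\B_{x'}=\binom k2+\dim\mathcal G$. So $Z$ has pure dimension $d$.

\begin{lem}\label{lem:step}
Inside $H_{2d}(\B_x)$ we have $H_{2d}(Z)=\bigoplus_{\eta\text{ compatible}}\omega_S\otimes L_{\mu(\eta')}$.
\end{lem}

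\begin{proof}
The inclusion of $H_{2d}(Z)$ is equivariant for $S_k\times W_{n-k}$, where $W_{n-k}$ is the group $W$ for $x'$ \cite{BM}. For this action $H_{2d}(Z)$ is a sum of copies of $\mathrm{sgn}\otimes H_{\mathrm{top}}(\B_{x'})$, one for each component of $\mathcal G$.

Let $\mu$ and $\mu'$ belong to $\lambda$ and $\lambda'$. By Pieri's rule, $\mathrm{sgn}\otimes L_{\mu'}$ occurs in $L_\mu$ at most once, and it occurs exactly when $\mu-\mu'$ is the indicator vector of a set $S'$ of rows. For each value $v$, the number of $j\in S'$ with $s_j=v$ equals the number of entries $\ge v$ in $s(\lambda)$ minus the number in $s(\lambda')$. This determines $S'$, except that for bad $\ell$ there is a choice of one row in each pair of length $\ell$.

For bad $\ell$, the entries of $s(\lambda')$ in the block of length $\ell-1$ decrease in steps of $1$. Entries of one colour in a symbol differ by at least $2$, so the colours alternate in that block. This forces compatibility and $S'=S$.

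Thus $\mu'$ arises from at most two $\mu$ if $\ell$ is good and $e>0$, corresponding to $\gamma=\pm1$, and from at most one otherwise. This bound is the number of components of $\mathcal G$. So $H_{2d}(Z)$ contains every copy of $\mathrm{sgn}\otimes L_{\mu'}$ in $H_{2d}(\B_x)$. The copy inside $L_\mu$ is $\omega_S\otimes L_{\mu'}$.
\end{proof}

\subsection{Towers}
A sequence of steps defines a \emph{tower} $Z\subseteq\B_x$: we require $F_k\in\mathcal G$ and impose the remaining steps on the flag induced in $F_k^\perp/F_k$. A class is compatible with the tower if its successive images $\eta,\eta',\dots$ are compatible with the successive steps. Steps only merge neighbouring blocks. So, for any $c\in\eta$, each set $S$ still consists of the first $a$ rows of $c$ and the rows of colour $\gamma$ among the next $2e$.

\begin{lem}\label{lem:tower}
For a tower with $t$ steps,
\[
H_{2d}(Z)=\bigoplus_{\eta\text{ compatible}}\omega_{S_1}\otimes\dots\otimes\omega_{S_t}\otimes L_{\mu(\eta^{(t)})},
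\]
and this space generates $H_*(Z)$ over $\C[X_1,\dots,X_n]$.
\end{lem}

\begin{proof}
The formula follows by iterating Lemma~\ref{lem:step}. For generation we use induction on $t$, the case $t=0$ being Fact~\ref{fact:kato}. The tower is a fiber bundle over the variety of flags $F_1\subset\dots\subset F_k$ with $F_k\in\mathcal G$, and its fiber is a tower for $x'$. Each component of the base is smooth, projective and simply connected, with cohomology generated by $X_1,\dots,X_k$. Base and fiber have only even homology, so the Serre spectral sequence degenerates. The associated graded of $H_*(Z)$ is the tensor product of the two homologies, which is generated in top degree.
\end{proof}

The \emph{colour} of an odd block is the common colour of its first and last row. Its \emph{level} is the unordered pair of heights before and after it. Even blocks do not change the height.

\begin{lem}\label{lem:clear}
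Let $\psi$ be a class, and let $T$ be a good block of length $m$.
\begin{enumerate}
\item Let $P$ be a longer good block, and suppose the colours of the odd blocks strictly between $P$ and $T$ sum to zero. Some tower compatible with $\psi$ brings $P$ to length $m+2$ and all rows in between to length $m+1$, without merging $P$ or $T$ with another block.
\item Suppose the colours of all odd blocks above $T$ sum to zero. Some tower compatible with $\psi$ brings all rows above $T$ to length $m+1$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the good integers greater than $m$ which are smaller than the current length of $P$ in case (1), or at most the current $\lambda_1$ in case (2). If one of them has even multiplicity, possibly zero, take the step there. Otherwise they all occur as odd blocks, with colours summing to zero. If there are any, two neighbouring ones have opposite colours, and we take the step at the bad integer between them. Each step is compatible and decreases $n$. The process ends when no such good integer is left.
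\end{proof}

\section{The cup product and the proof of Theorem~\ref{thmB}}

\subsection{The alternating colourings}
Let $u_0\in\uu_{c^0}$ send $e_j$ to $e_{j-1}$. Its $B_K$-orbit is dense in $\uu_{c^0}$, and $e_1^*$ generates $V^*$ over $\C[u_0]$. Hence $Y_{c^0}$ is generated over $\C[X]$ by $y_0=[u_0;(e_1^*)^{\otimes n}]$. This class is nonzero and $W$-invariant, so it is a constant. We rescale the isomorphism $H_{\eta_0}\cong M_{\eta_0}$ so that $y_0=1$.

In type $D$, interchanging $V^+$ and $V^-$ gives an involution which maps $M_\eta$ to $M_{-\eta}$. It commutes with the $X_i$ and with $S_n$, and anticommutes with the sign changes. Cap product with $\varepsilon$ has the same properties. Since $M_\eta$ is generated by an irreducible $W$-module, the two operators are proportional on each $M_\eta$. We make them equal by rescaling one of $M_{\pm\eta}$ when $\eta\ne-\eta$, leaving $M_{\eta_0}$ unchanged, and by choosing the sign of $\varepsilon$ otherwise. This proves Theorem~\ref{thmB}(1).

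\subsection{Vanishing criteria}
\begin{lem}\label{lem:flag}
Consider one of the following bundles over a variety $Y$, with Chern roots $X_1,\dots,X_k$.
\begin{enumerate}
\item The flag bundle of a vector bundle of rank $k\ge2$. Let $I$ be the ideal generated by the products $\hat X_l=\prod_{i\ne l}X_i$.
\item The isotropic flag bundle of a symplectic bundle of rank $2k$ or an orthogonal bundle of rank $2k+1$. Let $I=(X_1\cdots X_k)$.
\end{enumerate}
Then every cohomology class annihilated by $I$ lies in $I$. In particular, the product of two such classes is zero.
\end{lem}

\begin{proof}
Put $R=\C[X_1,\dots,X_k]$ and $N=H^*(Y)$. The cohomology is $R\otimes_\Lambda N$, where $\Lambda$ is the ring of invariants of the relevant Weyl group.

(1) The ideal $I$ contains the elementary symmetric polynomials $\sigma_{k-1}$ and $\sigma_k$. Put $\Lambda'=\Lambda/(\sigma_{k-1},\sigma_k)$ and $R'=R\otimes_\Lambda\Lambda'$, and let $I'$ be the image of $I$ in $R'$. A class killed by $I$ lies in $R'\otimes_{\Lambda'}N'$, where $N'\subseteq N$ is the annihilator of $\sigma_{k-1}$ and $\sigma_k$.

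The ring $R/I$ is the Stanley--Reisner ring of a skeleton of a simplex. It is Cohen--Macaulay of dimension $k-2$ and degree $\binom k2$, and $\sigma_1,\dots,\sigma_{k-2}$ is a system of parameters. So it is free over $\Lambda'$ of rank $\binom k2(k-2)!=k!/2$. Hence $I'$ is a direct summand of $R'$ of half the rank.

Moreover $I'^2=0$. Indeed $\sigma_k$ divides $\hat X_l\hat X_m$ for $l\ne m$, and $\sum_m\hat X_m=\sigma_{k-1}$. Integration over the fiber is a perfect $\Lambda'$-valued pairing on $R'$, so it identifies $R'/I'$ with the dual of $I'$. A class killed by $I$ is orthogonal to $I'$, and therefore lies in $I'\otimes N'$.

(2) Put $z=X_1\cdots X_k$. Then $R$ is free over $\Lambda\oplus\Lambda z$, and $z^2\in\Lambda$. So the cohomology is a sum of copies of $N\oplus Nz$, in which the kernel of $z$ lies in $Nz$.
\end{proof}

For colourings $c$ and $c'$, consider the signs $(-1)^{j-1}c_jc'_j$ on the good rows. If they do not define a class, then the product of the characters of $c$ and $c'$ does not occur in $H^*(\B_x)$, and $Y_cY_{c'}=0$. We assume from now on that they define a class $\psi$. Then $Y_cY_{c'}$ lies in $M_\psi^*$, or in $M_\psi^*+M_{-\psi}^*$ in type $D$.

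A step of a tower \emph{detects} a compatible colouring $c$ if
\begin{equation}\label{eq:detect}
\max_{j\le a+2e}\gamma g_j-\min_{i\le a}\gamma g_i\ge2.
\end{equation}
This holds in particular if $c$ does not alternate on the first $a$ rows.

\begin{lem}\label{lem:crit}
Let $Z$ be a tower compatible with $\psi$. Then $Y_cY_{c'}=0$ in each of the following cases.
\begin{enumerate}
\item[(a)] One of $c,c'$ is incompatible with $Z$.
\item[(b)] Some step detects both $c$ and $c'$.
\item[(c)] The tower ends with $(1^r)$ in type $B$ or $(1^{r-1},0)$ in type $C$, and both $c$ and $c'$ have a negative height.
\end{enumerate}
\end{lem}

\begin{proof}
The space $Y_cY_{c'}$ is an $\A$-submodule. If it is nonzero, then by Fact~\ref{fact:kato} it meets the top degree, so it contains $L_{\mu(\psi)}^*$ or $L_{\mu(-\psi)}^*$. In type $D$ the tower is also compatible with $-\psi$. By Lemma~\ref{lem:tower}, $Y_cY_{c'}$ then has nonzero restriction to $Z$. So it suffices to show that this restriction vanishes. In case (a), one of the two factors restricts to zero by Lemma~\ref{lem:tower}.

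(b) Let $U$ be the span of the $e_j$ with $j\in S$, and let $u\in\uu_c$. The operator $u$ maps each basis vector to earlier ones of the opposite colour. So its kernel on the part of $U$ of colour $\gamma$ has dimension at least $\gamma g_j$ for every $j\le a+2e$. On the other part the dimension is at least $-\gamma g_i$ for every $i\le a$. By \eqref{eq:detect}, $u|_U$ has rank at most $k-2$. Applying $u$ to any $k-1$ tensor factors of $\omega_S$ therefore gives zero.

By Lemma~\ref{lem:tower}, the restriction of $Y_c$ to $Z$ is killed by all products of $k-1$ distinct Chern classes belonging to this step. The same holds for $Y_{c'}$. The part of the flag chosen in this step is an arbitrary complete flag in a $k$-dimensional space, so Lemma~\ref{lem:flag}(1) applies.

(c) The last nilpotent operator is zero, so $Z$ is an isotropic flag bundle. By \eqref{eq:mu}, the last factor in Lemma~\ref{lem:tower} is spanned by the antisymmetrized product of the basis of $V^-$. If $c$ has a negative height, then no $u\in\uu_c$ is injective on $V^-$. So the product of the last $\dim V^-$ Chern classes kills the restriction of $Y_c$, and likewise that of $Y_{c'}$. Apply Lemma~\ref{lem:flag}(2).
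\end{proof}

\subsection{Proof of Theorem~\ref{thmB}(2)}
Call a class \emph{low} if $r$ is odd, the block of length $m_0$ is odd, and the height at the end of every longer block is at most $0$. The height just before the block of length $m_0$ is then $0$. For a low class $\psi$, Lemma~\ref{lem:clear}(2) gives a compatible tower which brings all longer rows to length $m_0+1$. In type $B$ we add the step at $2$ if there are such rows. We fix such a tower $Z_\psi$. It ends as in Lemma~\ref{lem:crit}(c).

\begin{prop}\label{prop:van}
Let $c,c'$ be non-alternating with $Y_cY_{c'}\ne0$. Then $\psi$ is low, one of $c,c'$ is exceptional, and the other has no negative height.
\end{prop}

\begin{proof}
Let $p$ be the least index with $c_p=c_{p-1}$, and define $p'$ in the same way for $c'$. We may assume $p'\le p$. Row $p$ is the first row of a good block or of a pair. Let $Q$ be the block containing it.

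\emph{Case 1: $Q$ is good and even.} The step at its length has $a=p-1$ and $\gamma=c_p=c_{p-1}$, so it detects $c$. It detects $c'$ as well, because either $p'\le a$ or $p'=p$. This contradicts Lemma~\ref{lem:crit}(b).

Otherwise let $m$ be the length of $Q$ if $Q$ is good, and that length minus $1$ if $Q$ is bad. A step compatible with $\psi$ and having $a\ge p$ would detect both colourings, so there is no such step. Hence every good integer from $m_0$ to $m$ occurs as an odd block, and all these blocks have the same colour in $\psi$. Let $T$ be the block of length $m$.

\emph{Case 2: some longer odd block has the same level as $T$ in $\psi$.} Let $P$ be the last such block. Its colour is opposite to that of $T$, and the colours of the odd blocks in between sum to zero. Apply Lemma~\ref{lem:clear}(1), followed by the step at $m+1$. This tower is compatible with $\psi$, so by Lemma~\ref{lem:crit}(a) it is compatible with $c$ and $c'$. In its final step, row $a$ is the last row of $P$, and the next $2e$ rows are those between $P$ and $T$.

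Suppose $Q=T$. Then $p-1-a$ is even, and $c$ alternates above row $p$. So $c_a=c_{p-1}=c_p$, and $c$ is incompatible with the final step, a contradiction.

So $Q$ is the bad block directly above $T$. For $c$ we have $\gamma=c_a=c_{p-1}=c_p$, hence $\gamma(g_p-g_{a-1})=2$. Thus the final step detects $c$.

It also detects $c'$. This is clear if $p'\le a$, so let $a<p'\le p$. Write $g'$ for the heights of $c'$, and put $\gamma'=c'_a$. Since $c$ alternates above row $p$, the colouring $c'$ agrees with $\psi$ up to one overall sign on the good rows above $T$. No odd block between $P$ and $T$ has the level of $P$. Therefore $\gamma'(g'_j-g'_a)\ge0$ whenever row $j$ ends a block or pair in that range. This applies to $j=p'-1$. By alternation $g'_{p'-1}\in\{g'_a,g'_a-\gamma'\}$, so $g'_{p'-1}=g'_a$. It follows that $c'_{p'}=c'_{p'-1}=\gamma'$ and $\gamma'(g'_{p'}-g'_{a-1})=2$. This contradicts Lemma~\ref{lem:crit}(b).

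\emph{Case 3: no longer odd block has the level of $T$.} Then $T$ moves the height of $\psi$ away from $0$, and all shorter odd blocks continue in that direction. Since $g_r\in\{0,1\}$, the block $T$ leads from height $0$ to height $1$, and $m=m_0$. So $\psi$ is low, and $c$ alternates on the rows longer than $m_0+1$.

Suppose $c$ is not exceptional. Then $c_1=+1$, so $c\in\eta_0$ and $c'\in\psi$. Row $p$ begins a pair of length $m_0+1$, and $g_p=-1$. As $\psi$ is low, all heights of $c'$ are at most $1$. Since $c'$ is not alternating, one of them is negative. This contradicts Lemma~\ref{lem:crit}(c) for $Z_\psi$.

Hence $c$ is exceptional, and in particular $g_1=-1$. By Lemma~\ref{lem:crit}(c) again, $c'$ has no negative height.
\end{proof}

\subsection{The remaining products}
Assume that exceptional colourings exist, so that the type is $B$ or $C$. They all belong to one class $\eta_*$, which agrees with $-c^0$ on the good rows longer than $m_0$ and with $c^0$ on the block of length $m_0$.

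Let $\psi$ be low. For $\eta$ compatible with $Z_\psi$, the summand in Lemma~\ref{lem:tower} is a line. It is spanned by an explicit tensor product $\omega_\eta\in M_\eta$ of antisymmetrized vectors. For other $\eta$ put $\omega_\eta=0$. Define
\[
\int f=\langle y_0,f\omega_{\eta_0}\rangle\qquad\text{for }f\in\C[X].
\]
Let $R_\psi$ be the quotient of $\C[X]$ by the radical of the form $(f,f')\mapsto\int ff'$. For $\alpha\in M_\eta^*$, define $\varrho(\alpha)\in R_\psi$ by
\[
\int f\varrho(\alpha)=\langle\alpha,f\omega_\eta\rangle\qquad\text{for all }f\in\C[X].
\]
The proof below shows that this element exists.

\begin{prop}\label{prop:exc}
After rescaling the isomorphisms $H_\eta\cong M_\eta$, the following holds. Let $c$ be exceptional, let $c'$ be non-alternating without negative heights, and let $\alpha\in Y_c$ and $\beta\in Y_{c'}$. If the product class $\psi$ is undefined or not low, then $\alpha\beta=0$. Otherwise $\alpha\beta\in M_\psi^*$ is determined by
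\begin{equation}\label{eq:prod}
\langle\alpha\beta,\,wf\omega_\psi\rangle=\int f\,\varrho(w^{-1}\alpha)\,\varrho(w^{-1}\beta)\qquad(w\in W,\ f\in\C[X]).
\end{equation}
\end{prop}

\begin{proof}
The first claim is part of Proposition~\ref{prop:van}. Let $\psi$ be low, and let $C$ be a component of $Z_\psi$. It is an iterated bundle of flag varieties and Lagrangian Grassmannians. So it is smooth and projective, and $H^*(C)$ is generated by the $X_i$.

The class $\eta_0$ is compatible with every tower, and it is the only class with trivial character. Hence $A$ permutes the components of $Z_\psi$ transitively. Therefore $[C]=\sum_\eta t_\eta\omega_\eta$, with $t_\eta\ne0$ for all compatible $\eta$. Poincar\'e duality now gives $H^*(C)=R_\psi$ and $\alpha|_C=(t_\eta/t_{\eta_0})\varrho(\alpha)$ for $\alpha\in M_\eta^*$.

Let $\eta$ be the class of $c'$, which is determined by $\psi$. If $\eta$ or $\eta_*$ is incompatible, both sides of \eqref{eq:prod} vanish. Otherwise, restriction to $C$ is a ring homomorphism, so \eqref{eq:prod} holds up to the factor
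\[
t_{\eta_*}t_\eta/(t_{\eta_0}t_\psi).
\]
This factor is $1$ if $\eta$ or $\eta_*$ equals $\eta_0$. In the other cases the first good row has colour $+$ in $\eta$, because $c'$ has no negative height, and it has colour $-$ in $\eta_*$ and in $\psi$. Also $\psi\ne\eta_*$. Thus $\psi$ does not occur as $\eta_0$, $\eta_*$ or $\eta$ in any of these factors. We can therefore rescale each such $M_\psi$ independently to make its factor $1$.

Finally, the vectors $wf\omega_\psi$ span $M_\psi$, so \eqref{eq:prod} determines $\alpha\beta$.
\end{proof}

This completes the proof of Theorem~\ref{thmB}.

\begin{ex}\label{ex:nonzero}
Take $\lambda=(8,6,4,2,0)$ in type $C$, with $c=(-,+,-,+,+)$ and $c'=(+,+,-,-,+)$. The tower $Z_\psi$ has steps at $5,4,3,2$. Let $u\in\uu_c$ send $e_j$ to $e_{j-1}$ for $2\le j\le4$ and kill $e_5$, and put $\alpha=[u;(e_1^*)^{\otimes10}]$. Comparing $\omega_{\eta_*}$ with $\omega_{\eta_0}$ gives $\varrho(\alpha)=\pm X_9X_{10}$. A general element of $\uu_{c'}$ is injective on $V^-$. So, with $\eta$ the class of $c'$, the map $X_9X_{10}\omega_\eta$ does not vanish on $\uu_{c'}$. By \eqref{eq:prod}, $\alpha Y_{c'}\ne0$.
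\end{ex}

\section{Restriction from the flag variety and the proof of Theorem~\ref{thmC}}
The last assertion of Theorem~\ref{thmC} lists the cases in which there is only one class, up to sign in type $D$. These are the cases in which $A$ acts trivially.

For the first assertion put $\mu=\mu(\eta_0)$. By Theorem~\ref{thmB}(1), we must decide whether a map $f\in M_{\eta_0}$ which vanishes on $\uu_c$ for every alternating $c\in\eta_0$ is zero. Since $M_{\eta_0}=\A L_\mu$, the map $f$ extends to $\pp$, equivariantly for the parabolic subgroup $P_\mu\subseteq K$ that preserves the highest weight line. So the zero set of this extension is $P_\mu$-stable. We use the following observation.

\smallskip
$(*)$ \emph{A nilpotent colour-reversing operator on a space of dimension $(e+1,e)$ or $(e,e+1)$ is strictly triangular in a basis of alternating colours.}
\smallskip

Indeed, take homogeneous Jordan strings. Concatenate the strings of odd length alternately, and insert each string of even length before or after a vector of the appropriate colour.

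\subsection*{Condition (i) is sufficient}
Take a bad block together with the nearest row of an adjacent good block. By \eqref{eq:mu}, rows of the same colour in this set have the same $\mu_j$. So all colour-preserving changes of basis on these rows lie in $P_\mu$. Applying $(*)$ to one bad block after another conjugates any $u\in\uu_{\eta_0}$ into $\uu_{c^0}$. Hence $f=0$.

\subsection*{Condition (ii) is sufficient}
By $(*)$, each block can be made alternating by an element of $P_\mu$. We may start with the colour of any homogeneous kernel vector of the operator induced on that block. This settles the case of one block.

For two blocks of lengths $b+2$ and $b$, it remains to show that $f$ vanishes on $\uu_{\pm c}$, where
\[
c=(+,-,\dots,+,-\mid-,+,\dots,-,+).
\]
By symmetry we treat $\uu_c$. If $u\in\uu_c$ has $u_{j,j+1}=0$ for some pair, then the order of that block can be reversed, so $f(u)=0$. Hence $f=f'\prod u_{j,j+1}$ on $\uu_c$, the product being over all pairs. The map $f'$ is equivariant of weight $\nu=\mu+\sum(\epsilon_j-\epsilon_{j+1})$.

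The two rows $i,i+1$ at which the blocks meet have the same colour, and $\nu_i-\nu_{i+1}=-1$. The space $\uu_c$ is stable under the corresponding minimal parabolic subgroup of $K$. A rational module for that subgroup has no highest weight vector of weight $\nu$. So $f'=0$.

\subsection*{Necessity}
Suppose a bad block has no adjacent good block. Let $c$ be obtained from $c^0$ by reversing all pairs of that block. With sums and products over these pairs, put $\nu=\mu+\sum(\epsilon_j-\epsilon_{j+1})$ in the order $c$. By \eqref{eq:s}, the symbol entries of the block differ from all others by at least $3$, also after padding with zeros. So $\nu$ is a bipartition. For $0\ne\omega\in L_\nu$, the map
\[
f(u)=\Bigl(\prod u_{j,j+1}\Bigr)\omega
\]
is a nonzero element of $M_{\eta_0}$ that vanishes on $\uu_{c^0}$.

This finishes the proof unless $-c^0\in\eta_0$, which happens only in type $D$ with all parts even. In that case, if (ii) fails, two blocks differ in length by at least $4$. Their symbol entries then differ by at least $4$. Apply the construction to both blocks at once, reversing $c^0$ on one and $-c^0$ on the other. The weight $\nu$ is again a bipartition, and $f$ vanishes on $\uu_{\pm c^0}$.\qed

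\appendix
\section{Counting dimensions}
\begin{prop}\label{prop:dim}
We have $\sum_\eta\dim M_\eta=\dim H_*(\B_x)$.
\end{prop}

\begin{proof}
Let $d_m$ be the multiplicity of $m$ in $\lambda$. Write $\lambda^{m,11}$ for the result of shortening two rows of length $m$ by $1$, and $\lambda^{m,2}$ for the result of shortening one by $2$. Both sides of the proposition equal $1$ for $n=0$. We show that both satisfy
\begin{equation}\label{eq:rec}
D(\lambda)=\sum_{m\ge1}2\lfloor d_m/2\rfloor D(\lambda^{m,11})+\sum_{m\ge2,\ d_m\text{ odd}}D(\lambda^{m,2}).
\end{equation}

\emph{The Springer fiber} (compare \cite{Ki}). The dimension of $H_*(\B_x)$ is the Euler characteristic. Stratify by the line $F_1\subseteq\ker x$. The lines in $N_m$ but not in $N_{m+1}$ form an affine bundle over $\mathbb P(N_m/N_{m+1})$. The isotropic locus in this projective space has Euler characteristic $2\lfloor d_m/2\rfloor$, and over it $F_1^\perp/F_1$ has type $\lambda^{m,11}$. Its complement has Euler characteristic $d_m-2\lfloor d_m/2\rfloor$. It contributes only for $m\ge2$, and gives type $\lambda^{m,2}$. This proves \eqref{eq:rec}.

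\emph{The modules.} By Proposition~\ref{prop:gen} and Weyl's character formula, $\dim M_\eta/n!$ is the coefficient of $z^\mu$ in
\[
e^{z_1+\dots+z_r}\prod_{\substack{j<k\\ \text{not a pair}}}(1-z_k/z_j)^{c_jc_k}\prod_{\text{pairs}}\ \sum_{i\in\mathbb Z}(z_j/z_{j+1})^i,
\]
where the first product is expanded in the $z_k/z_j$. The last factor identifies the two variables of each pair. All factors linking that pair to other rows then cancel. So a pair of length $b$ contributes the factor $\pi_b=2^b/b!$. Put $\pi_b=0$ for $b<0$.

For any sequence $\mathbf m=(m_1,\dots,m_t)$ of good integers, with $t\equiv r\pmod2$ in types $B$ and $D$, define
\[
\zeta(\mathbf m)=\sum_c\,[z^\mu]\ e^{z_1+\dots+z_t}\prod_{j<k}(1-z_k/z_j)^{c_jc_k}.
\]
The sum is over all $c\in\{\pm1\}^t$ with $g_t\in\{0,1\}$, and $\mu$ is given by the first line of \eqref{eq:mu}. We claim that
\begin{equation}\label{eq:cliff}
\zeta(\dots,m,m',\dots)+\zeta(\dots,m',m,\dots)=2\pi_{(m+m')/2}\,\zeta(\dots\,,\dots),
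\end{equation}
where $m$ and $m'$ are omitted on the right.

Let the two entries be in positions $j,j+1$, and put $h=g_{j-1}-\kappa$. Fix the other colours and exponents. Let $\varphi(a,b)$ be the coefficient with exponents $a,b$ in these two variables, in the product of all factors except the one linking them.

If both entries have colour $\gamma$, their contribution is $\varphi(a,b+1)-\varphi(a+1,b)$, where $a=\frac{m+1}2+\gamma h$ and $b=\frac{m'+1}2+\gamma h$. Here $\varphi$ is symmetric, so the contribution changes sign when $m$ and $m'$ are interchanged.

For opposite colours, list the variable of colour $+$ first, and put $a=\frac{m+1}2+h$ and $b=\frac{m'-1}2-h$. Then $(m,m')$ coloured $(+,-)$ contributes $\sum_{i\ge0}\varphi(a+i,b-i)$, and $(m',m)$ coloured $(-,+)$ contributes $\sum_{i<0}\varphi(a+i,b-i)$. Together they act like a pair of length $(m+m')/2$. The other two colourings do the same, which proves \eqref{eq:cliff}.

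The equal-colour calculation also shows that a term of $\zeta$ vanishes if two equal neighbouring entries have the same colour. The variable $z_t$ occurs only with nonnegative exponents. Hence $\zeta(\mathbf m)=0$ if $m_t<0$. In type $C$ with $m_t=0$, only $c_t=(-1)^{t-1}$ contributes, and $\zeta(m_1,\dots,m_{t-1},0)=\zeta(m_1,\dots,m_{t-1})$. Consequently
\[
D(\lambda):=\sum_\eta\dim M_\eta=n!\,\zeta(\text{positive good parts})\prod_{\text{pairs}}\pi_b .
\]

By homogeneity, $\bigl(\sum_j\mu_j\bigr)\zeta(\mathbf m)=\sum_j\zeta(\mathbf m-2\epsilon_j)$ and $b\pi_b=2\pi_{b-1}$. Apply these identities to the product above. In a good block of length $m$, group the terms for its rows $2i-1$ and $2i$ and use \eqref{eq:cliff}. This gives $2\lfloor d_m/2\rfloor D(\lambda^{m,11})$. If $d_m$ is odd, the last row gives $D(\lambda^{m,2})$ for $m\ge2$ and zero for $m=1$. In a bad block of length $b$, each pair gives a factor $2\pi_{b-1}$. By \eqref{eq:cliff} with $m=m'=b-1$, these terms add up to $d_bD(\lambda^{b,11})$. This is \eqref{eq:rec}.
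\end{proof}

\end{document}
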